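\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\cc}{\operatorname{curl}\operatorname{curl}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\d}{\,\mathrm{d}}

\title[Thin elastic sheets of logarithmic energy]{The shape of thin elastic sheets of logarithmic energy: vertices, rulings and disclinations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a geometrically nonlinear model for a sheet of thickness $h$ that is flat up to finitely many disclinations. We prove a structure theorem for the limits of arbitrary deformations with energy $O(h^2\log\frac1h)$, without assuming symmetry, convexity or boundary conditions. There is a countable set of vertices, at each of which the sheet forms a developable cone on a small scale. Away from the vertices and disclinations all blow-ups of the limit are cylinders, and away from the closure of these points the limit is ruled by straight segments. Its creases cannot be curved. As applications, we prove the lower bound for d-cones conjectured by Brandman, Kohn and Nguyen, we show that almost minimizers for a disclination of either sign converge to the cone over a spherical elastica, and we show that the leading order energies of several disclinations do not add up.
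\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup and previous work}
A crumpled sheet of paper displays flat facets, straight ridges and sharp vertices, and close to a vertex it resembles a cone. In this article we derive a structure of this kind from a bound on the elastic energy alone.

For $\Theta>0$, let $C_\Theta$ be the cone with polar coordinates $r\ge0$, $\phi\in\R/\Theta\mathbb Z$ and metric $\mathrm dr^2+r^2\mathrm d\phi^2$. A \emph{sheet} is a connected surface $M$ without boundary, with a length metric for which every point $x$ has a neighborhood isometric to a ball about the apex of some $C_{\Theta(x)}$. We require $\Theta(x)=2\pi$ outside a finite set $\Sigma$. The points of $\Sigma$ are the \emph{disclinations}, positive if $\Theta<2\pi$ and negative if $\Theta>2\pi$. Planar domains, open balls in $C_\Theta$ and surfaces of polyhedra are sheets. The energy of $y\in W^{2,2}_{\mathrm{loc}}(M\setminus\Sigma;\R^3)$ is
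\begin{equation}\label{eq:energy}
I_h(y)=\int_M\Big(|Dy^TDy-\id|^2+h^2|D^2y|^2\Big)\d x\,,
\end{equation}
with derivatives taken in local Euclidean coordinates.

Let $\A_\Theta$ be the set of curves $\gamma\in W^{2,2}(\R/\Theta\mathbb Z;S^2)$ with $|\gamma'|=1$, and let $\kappa$ denote their geodesic curvature. The map $y_\gamma(r,\phi)=r\gamma(\phi)$ is an isometric immersion of $C_\Theta$ away from the apex, and $|D^2y_\gamma|=|\kappa|/r$. It is called a \emph{d-cone} if $\Theta=2\pi$ and $\kappa\not\equiv0$. Multiplying $y_\gamma$ by a cutoff function of $r/h$, we obtain a deformation of the unit ball with energy
\begin{equation}\label{eq:upper}
h^2\log\frac1h\int_0^\Theta\kappa^2\d\phi+O(h^2)\,.
\end{equation}
Thus $h^2\log\frac1h$ is the energy scale of conical singularities.

Below this scale, deformations with energy $O(h^2)$ are well understood. They converge to $W^{2,2}$ isometric immersions \cite{FJM}, and these are developable \cite{Kir,Pak,Hor}. At the logarithmic scale only particular problems have been treated. For one positive disclination, Olbermann \cite{Olb17,Olb18} determined the minimal energy up to $O(h^2)$ and proved that minimizers converge to the round cone. (He takes second derivatives in a reference disc, which changes the constant.) Kupferman, Maor and Padilla-Garza \cite{KMP25,KMP26} proved logarithmic lower bounds for disclinations of both signs. For a flat disc whose boundary and center are held in the position of a d-cone, the scaling law is due to Brandman, Kohn and Nguyen \cite{BKN}; see also \cite{MO}. Recently Conti and Dondl \cite{CD} removed the constraint at the center, provided that the boundary is clamped. They point out that their method gives no information on the shape of the sheet.

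The difficulty is that a logarithmic energy bound does not give a $W^{2,2}$ bound on any open set. Moreover, the sheet is free to create any number of singularities, at places and scales of its own choice. The theorem below covers all such sequences.

\subsection{Statement of results}
We write $L=\log\frac1h$. A \emph{low energy sequence} is a sequence of deformations $y_h$, with $h\to0$, such that
\begin{equation}\label{eq:low}
I_h(y_h)\le\Lambda h^2L
\end{equation}
for some $\Lambda$. It is bounded in $W^{1,4}_{\mathrm{loc}}(M)$ up to translations. We always normalize it and pass to a subsequence, so that
\[
y_h\to y\quad\text{locally uniformly},\qquad
\lambda_h:=L^{-1}|D^2y_h|^2\d x\overset{*}{\rightharpoonup}\lambda\,.
\]
Here $\lambda$ is a measure on $M$ of mass at most $\Lambda$. By weak lower semicontinuity $y$ is \emph{short}, that is, $Dy^TDy\le\id$.

A point $x\in M\setminus\Sigma$ is a \emph{vertex} if $\lambda(\{x\})>0$ and there are $x_h\to x$ and $r_h\to0$ such that a subsequence of the maps
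\begin{equation}\label{eq:blow}
v\mapsto r_h^{-1}\big(y_h(x_h+r_hv)-y_h(x_h)\big)
\end{equation}
converges locally uniformly to a d-cone. Let $V$ be the set of all vertices and disclinations. It is at most countable.

We call $y$ \emph{flat} at a point if it is an affine isometry near that point. A geodesic in $M\setminus\Sigma$ is \emph{taut} if $y$ maps it with unit speed onto a straight line segment, possibly of infinite length. We say that $y$ is \emph{ruled} in an open set $\Omega\subset M\setminus\Sigma$ if every non-flat point of $\Omega$ lies on a taut geodesic that cannot be prolonged as a geodesic of $\Omega$. Such a geodesic is a \emph{ruling}. Finally, in a Euclidean chart we consider the functions
\begin{equation}\label{eq:fa}
f_a(x)=b\cdot y(x)+c\,\big(|y(x)|^2-|x|^2\big)-a\cdot x\,,\qquad a\in\R^2,\ b\in\R^3,\ c\in\R\,.
\end{equation}

\begin{theorem}\label{thm:main}
Let $y$ be the limit of a low energy sequence on a sheet $M$.
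\begin{itemize}
\item[(i)] Fix a Euclidean chart in $M\setminus\Sigma$, and fix $b$ and $c$. For almost every $a$, all local extrema of $f_a$ are vertices. The set of those $a$ for which $f_a$ has a local extremum at a given point $x$ has measure at most $C|b+2cy(x)|^2\lambda(\{x\})$, where $C$ is an absolute constant.
\item[(ii)] The map $y$ is ruled in $M\setminus\overline V$.
\item[(iii)] Let $x\in M\setminus\Sigma$, and let $Y$ be a locally uniform limit of $v\mapsto r^{-1}(y(x+rv)-y(x))$ along a sequence $r\to0$. If $x\notin V$, then $Y$ is a cylinder: in suitable orthonormal coordinates, $Y(v)=v_1e+\xi(v_2)$ with $|e|=1$. If $x\in V$, then $Y$ is a cylinder or a cone $Y(v)=|v|\,\sigma(v/|v|)$ with $|\sigma|=1$.
\end{itemize}
\end{theorem}

For $c=0$, statement (i) says that almost every plane that locally supports the graph of a component of $y$ touches it at a vertex. In this sense the curvature of the limit is atomic. Statements (i) and (iii) remain informative if $V$ is dense. One cannot expect $y$ to be $C^1$ or isometric in general, since every short cylinder is the limit of a low energy sequence with $\lambda=0$.

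\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] Let $y$ be the limit of a low energy sequence, and let $\Gamma\subset M\setminus\Sigma$ be a $C^2$ arc. Suppose that on either side of $\Gamma$, the map $y$ is an isometric immersion of class $C^2$ up to $\Gamma$, and that the two gradients differ at every point of $\Gamma$. Then $\Gamma$ is straight.
\item[(b)] If $M$ is compact and $V$ is finite, then the limit is a polyhedron: it is flat outside finitely many geodesic segments with endpoints in $V$.
\item[(c)] Let $M$ be the unit disc and $y_\gamma$ a d-cone. Among deformations with $y=y_\gamma$ on the unit circle, the infimum of $I_h$ lies between two positive multiples of $h^2\log\frac1h$ for small $h$. Every low energy sequence with these boundary values has a vertex.
\end{itemize}
\end{corollary}

The lower bound in (c) was conjectured in \cite[Section 1.1]{BKN}. It is proved in \cite{CD} when the gradient is prescribed as well, and the case above is listed there as open.

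Our second result identifies the shape of a sheet with one disclination of arbitrary sign and size. We set
\[
\E(\Theta)=\min_{\gamma\in\A_\Theta}\int_0^\Theta\kappa^2\d\phi\,,
\]
and we call the minimizers and their cones \emph{optimal}. For $\Theta<2\pi$, Wirtinger's inequality shows that $\E(\Theta)=(4\pi^2-\Theta^2)/\Theta$ and that the optimal curves are circles. If $\Theta\in2\pi\mathbb N$, then $\E(\Theta)=0$; we leave this case aside.

\begin{theorem}\label{thm:one}
Let $\Theta\notin2\pi\mathbb N$, and let $M$ be the unit ball of $C_\Theta$. Then
\[
\inf I_h=\big(\E(\Theta)+o(1)\big)h^2\log\frac1h\,.
\]
If $I_h(y_h)=(\E(\Theta)+o(1))h^2\log\frac1h$, then up to translations, every subsequence of $y_h$ has a further subsequence that converges uniformly and in $W^{1,2}$ to an optimal cone.
\end{theorem}

The main assertion here is the convergence. It holds although an excess energy $o(h^2\log\frac1h)$ allows for unboundedly many small d-cones. Our last result shows that disclinations interact at leading order.

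\begin{theorem}\label{thm:several}
Let $M$ be a sheet with $\Theta(x)\notin2\pi\mathbb N$ for all $x\in\Sigma$, and suppose that two disclinations are joined by a geodesic segment. Then
\[
\liminf_{h\to0}\frac{\inf I_h}{h^2\log\frac1h}>\sum_{x\in\Sigma}\E(\Theta(x))\,.
\]
\end{theorem}

Remark \ref{rem} gives examples in which the left hand side is finite.

\subsection{Scientific context}
The focusing of stress into vertices and ridges is reviewed in \cite{Wit}. That the vertices are d-cones is usually taken as an ansatz; in Theorem \ref{thm:main} it is a conclusion. Negative disclinations were studied in \cite{SN}, and in \cite{MBG} their shape is described by cones over closed spherical elasticae. Theorem \ref{thm:one} justifies this reduction, in a model that allows self-intersections. Several positive disclinations were considered by Gladbach and Olbermann \cite{GO}, for convex deflections in the F\"oppl--von K\'arm\'an model.

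There is an analogy with Ginzburg--Landau vortices \cite{Jer,San}, where a logarithmic energy bound also forces a Jacobian to concentrate in points. Theorem \ref{thm:several} marks a difference: the energies of well separated vortices add up at leading order.

We do not identify the $\Gamma$-limit at the logarithmic scale, and we prove no upper bounds for closed shells or confined sheets. For those problems, Theorem \ref{thm:main} describes the sequences that satisfy \eqref{eq:low}, and it shows that every limit shape which violates its conclusions costs $\gg h^2\log\frac1h$.

\subsection{Connection to convex integration and rigidity results}
By the Nash--Kuiper theorem \cite{Nash,Kui}, the membrane term alone puts essentially no restriction on the limit beyond shortness. For planar domains this flexibility persists at the energies $h^\beta$ with $\beta<5/3$ \cite{CM}. Rigidity, on the other hand, is known for surfaces of bounded extrinsic curvature \cite{Pog}.

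The logarithmic scale is where the total absolute curvature of a well chosen mollification is just bounded. The idea of controlling the curvature created by mollification through an average over $\log\frac1h$ scales is due to Conti and Dondl \cite{CD}, and Lemmas \ref{lem:point} and \ref{lem:scale} are variants of their estimates. They rest on a commutator argument as in \cite{CET,CDS} and on a square function estimate as in \cite{Dor}.

We add three ingredients. First, when the curvature is tested against a function of the gradient, the result is \emph{cubic} in the oscillation of the gradient, whereas the energy is quadratic. As in concentration-compactness \cite{Lio}, the limit is therefore atomic, and a grouping of the concentration points in the spirit of \cite{Jer,San} produces the d-cones. Second, we convert this information into a maximum principle for the functions \eqref{eq:fa} that survives uniform convergence. For smooth isometric immersions these functions solve $\det D^2f_a=0$, which is a form of Darboux's equation; they also appear in Brehm's proof of the Kirszbraun theorem \cite{Bre}. Third, for Theorem \ref{thm:one} we transport sign changes from a small scale to the macroscopic one, and compare them by Crofton's formula.

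\subsection*{Notation}
A \emph{Euclidean disc} is a ball in $M\setminus\Sigma$ that is identified isometrically with a planar disc. Averages are denoted by $\fint$, and $\cc G=G_{11,22}+G_{22,11}-2G_{12,12}$. The constants $C$ never depend on $h$, and those in Section \ref{sec:moll} are absolute. Subsequences are not relabeled.

\section{Proof of Theorem \ref{thm:main}}

\subsection{The curvature of a mollified deformation}\label{sec:moll}
Let $w_\e$ denote the convolution of $w$ with a fixed radial mollifier, rescaled to have support in $B_\e$. This does not depend on the Euclidean chart. For a deformation $w$ we set
\begin{gather*}
\theta_\e(x)^2=\min_{\Pi\text{ affine}}\fint_{B_\e(x)}|Dw-D\Pi|^2\,,\qquad
\beta_\e(x)^2=\min_{\Pi\text{ quadratic}}\fint_{B_\e(x)}|Dw-D\Pi|^2\,,\\
\omega_\e(x)=\fint_{B_\e(x)}|Dw^TDw-\id|\,.
\end{gather*}
Note that
\begin{equation}\label{eq:double}
\theta_\e(x)\le2\theta_{2\e}(x')\qquad\text{if }|x-x'|\le\e\,.
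\end{equation}
For $u=w_\e$ we write $G=Du^TDu-\id$ and $n=u_{,1}\times u_{,2}$. As in \cite{Olb18}, we use the linearized Gauss curvature
\begin{equation}\label{eq:K}
\K:=\sum_{i=1}^3\det D^2u_i=-\frac12\cc G\,.
\end{equation}

\begin{lemma}\label{lem:point}
Let $f=b\cdot u+c(|u|^2-|x|^2)$ and $m=b+2cu$. At every point where $\omega_\e\le1$, we have
\begin{gather}
\theta_\e+|Du|\le C\,,\qquad \e|D^2u|\le C\theta_\e\,,\qquad |G|+\e|DG|\le C(\theta_\e^2+\omega_\e)\,,\label{eq:p1}\\
|\K|\le C\e^{-2}(\beta_\e^2+\omega_\e)\,,\label{eq:p2}\\
\big|\det D^2f-(m\cdot n)^2\K\big|\le C(|m|+|c|\e)^2\,\e^{-2}(\theta_\e^3+\omega_\e)\,.\label{eq:p3}
\end{gather}
\end{lemma}

\begin{proof}
Since $\fint_{B_\e(x)}|Dw|^2\le C$, the first two bounds are immediate. Consider the symmetric bilinear expression
\[
Q(v,w)=\sym\big[(Dv^TDw)_\e-Dv_\e^TDw_\e\big]\,.
\]
Then $G=(Dw^TDw-\id)_\e-Q(w,w)$, and
\begin{equation}\label{eq:Q}
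|D^jQ(v,v)(x)|\le C\e^{-j}\fint_{B_\e(x)}|Dv|^2\,,\qquad j=0,1,2\,.
\end{equation}
If $\Pi$ is affine, then $Q(w,w)=Q(w-\Pi,w-\Pi)$, which gives the rest of \eqref{eq:p1}. If $\Pi$ is quadratic, then $D\Pi_\e=D\Pi$, and polarization of \eqref{eq:K} gives
\[
\cc\sym(D\Pi^TDv)=-\sum_i\operatorname{cof}D^2\Pi_i:D^2v_i\,.
\]
This operator has constant coefficients, so it commutes with convolution, and $\cc Q(\Pi,v)=0$. Hence $\cc Q(w,w)=\cc Q(w-\Pi,w-\Pi)$, and \eqref{eq:p2} follows from \eqref{eq:Q}.

Next we claim that for every vector $m$,
\begin{equation}\label{eq:gauss}
\big|\det(m\cdot D^2u)-(m\cdot n)^2\K\big|\le C|m|^2\e^{-2}(\theta_\e^3+\omega_\e)\,.
\end{equation}
If $|G|>1/2$, then $\theta_\e^3+\omega_\e\ge1/C$, and this follows from \eqref{eq:p1}. Otherwise let $\nu=n/|n|$, and write $u_{,ij}=N_{ij}\nu+T_{ij}$ with $T_{ij}$ tangential. Since $2T_{ij}\cdot u_{,l}=G_{jl,i}+G_{il,j}-G_{ij,l}$, we have $|T|\le C|DG|$. Therefore
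\[
\det(m\cdot D^2u)=(m\cdot\nu)^2\det N+O\big(|m|^2|D^2u||DG|\big)\,.
\]
Summing over an orthonormal basis gives $\K=\det N+O(|D^2u||DG|)$. Together with $|n|^2=1+O(|G|)$ and \eqref{eq:p1}, this proves \eqref{eq:gauss}. Finally $D^2f=m\cdot D^2u+2cG$, so \eqref{eq:p3} follows from \eqref{eq:gauss} and \eqref{eq:p1}.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $y_h$ be a low energy sequence. Let $A_h\subset M$ be measurable sets such that $B_{8h^{1/8}}(x)$ is a Euclidean disc for all $x\in A_h$, and let $A_h'$ be the union of these discs. For small $h$ there is $\e=\e(h)\in[h^{1/4},h^{1/8}]$ such that, for $w=y_h$,
\begin{equation}\label{eq:good}
\int_{A_h}\e^{-2}\big(\beta_\e^2+\theta_{2\e}^{5/2}\big)\d x\le C\lambda_h(A_h')\,,\qquad \sup_{A_h}\e^{-2}\omega_\e\to0\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $\e_0=h^{1/4}$ and $\e_1=h^{1/8}$. For $\e_0\le\e\le2\e_1$ we have $\e^{-2}\omega_\e\le C\e^{-3}h\sqrt{\Lambda L}\to0$. This proves the second claim, and it shows that $\theta_{2\e}\le C$. Since $\log(\e_1/\e_0)=L/8$, it remains to prove
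\begin{equation}\label{eq:carleson}
\int_{\e_0}^{\e_1}\int_{A_h}\e^{-2}\big(\beta_\e^2+\theta_{2\e}^{5/2}\big)\d x\,\frac{\mathrm d\e}{\e}\le C\int_{A_h'}|D^2y_h|^2\d x\,.
\end{equation}
Cover $A_h$ by discs $B_{\e_1}(x_j)$ with $\e_1$-separated centers in $A_h$. The discs $B_{4\e_1}(x_j)$ have bounded overlap, so we may treat each of them separately. By a cutoff and Poincar\'e's inequality, there is $F\in W^{1,2}(\R^2)$ that differs from $Dy_h$ by a constant on $B_{3\e_1}(x_j)$ and satisfies $\|DF\|_{L^2}\le C\|D^2y_h\|_{L^2(B_{4\e_1}(x_j))}$.

Taking for $\Pi$ the second order Taylor polynomial of $(y_h)_\e$ at $x$, we find
\[
\beta_\e(x)^2\le\fint_{B_\e}|F(x+z)-F_\e(x)-DF_\e(x)z|^2\d z\qquad\text{on }B_{\e_1}(x_j)\,.
\]
By Plancherel's theorem, the integral of the right hand side over $\R^2$ is at most $C\int\min(\e^4|\xi|^4,1)|\widehat F|^2\d\xi$. Now use $\int_0^\infty\e^{-3}\min(\e^4|\xi|^4,1)\d\e=|\xi|^2$.

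For the other term, let $\mathcal M$ be the maximal function of $|DF|$. The Sobolev--Poincar\'e inequality gives $\theta_{2\e}\le C\min(\e\mathcal M,1)$. We have $\int_0^\infty\e^{-3}\min(\e\mathcal M,1)^{5/2}\d\e=\frac52\mathcal M^2$ and $\|\mathcal M\|_{L^2}\le C\|DF\|_{L^2}$. This proves \eqref{eq:carleson}.
\end{proof}

With this choice of $\e$ we write
\[
u_h=(y_h)_\e\,,\qquad f_h=b\cdot u_h+c(|u_h|^2-|x|^2)\,,\qquad m_h=b+2cu_h\,.
\]
Morrey's inequality gives $|u_h-y_h|\le C\e^{1/2}$ on $A_h$. If the sets $A_h$ have bounded area, then the two lemmas and \eqref{eq:double} yield
\begin{equation}\label{eq:mass}
\int_{A_h}|\det D^2f_h|\d x\le C\sup_{A_h}(|m_h|+|c|\e)^2\,\big(\lambda_h(A_h')+o(1)\big)\,.
\end{equation}

For a closed Euclidean disc $\overline B$ and fixed $b,c$, consider the open set
\[
P(B)=\Big\{a\in\R^2:\ \max_{\overline B}f_a>\max_{\partial B}f_a\Big\}\,.
\]
Each $a\in P(B)$ belongs to $\nabla f_h(B)$ for small $h$. Fatou's lemma, the area formula and \eqref{eq:mass} therefore give
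\begin{equation}\label{eq:P}
|P(B)|\le C\sup_B|b+2cy|^2\,\lambda(\overline B)\,.
\end{equation}

\subsection{Ruled maps and cones}
We shall use three elementary facts about short maps.

\begin{itemize}
\item[(F1)] If a short map on a convex planar set preserves the distances between finitely many points, then it is an affine isometry on their convex hull. This is the equality case of the triangle inequality, applied along segments.
\item[(F2)] If a short map $Y$ on the plane, or on the half-plane $\{x_2>0\}$, is taut on a line $\{x_2=d\}$, then $\partial_1Y$ is a constant unit vector $e$. Indeed, letting $t\to\pm\infty$ in $|Y(x)-Y(t,d)|\le|x-(t,d)|$ shows that $e\cdot Y-x_1$ is constant, where $e$ is the direction of the image of the line.
\item[(F3)] Let $Y$ be short on a ball about the apex of $C_\Theta$, with $Y(0)=0$. If every non-flat point other than the apex lies on a taut radius, then $Y=r\sigma(\phi)$ with $|\sigma|=1$. Indeed, a radius that consists of flat points is also taut.
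\end{itemize}

\begin{lemma}\label{lem:ruled}
Let $y$ be short.
\begin{itemize}
\item[(a)] Suppose that $P(B)=\emptyset$ for all $b,c$. Then every $x\in B$ lies in the relative interior of the convex hull of finitely many points of $\partial B$, and $y$ is an affine isometry on this hull.
\item[(b)] If the hypothesis of (a) holds for all closed Euclidean discs in an open set $\Omega\subset M\setminus\Sigma$, then $y$ is ruled in $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z(x)=(x,y(x),|y(x)|^2-|x|^2)\in\R^6$. By assumption, every linear function of $Z$ attains its maximum over $\overline B$ on $\partial B$. Hence $Z(x)=\sum_it_iZ(x_i)$, with $x_i\in\partial B$, $t_i>0$ and $\sum_it_i=1$. Expanding the squares, we obtain
\[
\sum_{i,j}t_it_j\big(|x_i-x_j|^2-|y(x_i)-y(x_j)|^2\big)=0\,.
\]
All terms are nonnegative, so they vanish, and (a) follows from (F1).

In the situation of (b), every point of $\Omega$ is thus interior to a taut segment. Let $x$ be non-flat, and prolong such a segment as long as it remains taut. Suppose that it ends at a point $x'\in\Omega$. There is a taut segment with midpoint $x'$, and it cannot be collinear with the first one. Develop a thin neighborhood of the first segment into the plane, and normalize $x'=0$ and $y(x')=0$. Then there are unit vectors $v,v',e,e'$ with
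\[
y(tv)=te\quad(0\le t\le T)\,,\qquad y(t'v')=t'e'\quad(|t'|\le\delta)\,,
\]
where $x=tv$ for some $0<t<T$, and $\delta$ is small. Shortness, used for both signs of $t'$, gives $e\cdot e'=v\cdot v'$. By (F1), $y$ is an affine isometry on the triangle with corners $Tv$ and $\pm\delta v'$. This triangle contains $x$ in its interior, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $Y_h$ be deformations of balls that exhaust $C_\Theta$, with $Y_h(0)=0$ and $DY_h^TDY_h\to\id$ in $L^2_{\mathrm{loc}}(C_\Theta)$. Suppose that for some $K$,
\begin{equation}\label{eq:growth}
\limsup_{h\to0}\int_{\{|\log r|<j\}}|D^2Y_h|^2\d x\le Kj\qquad\text{for all }j\ge1\,.
\end{equation}
Then a subsequence converges to a cone $y_\gamma$ with $\gamma\in\A_\Theta$, locally uniformly and weakly in $W^{2,2}_{\mathrm{loc}}(C_\Theta\setminus\{0\})$.
\end{lemma}

\begin{proof}
A subsequence converges in this sense to an isometric immersion $Y$, which inherits the bound \eqref{eq:growth}. On bounded sets away from the apex, the constant sequence $Y$ has low energy and $\lambda=0$. By \eqref{eq:P} and Lemma \ref{lem:ruled}, $Y$ is ruled away from the apex. (This is the classical developability theorem.)

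Suppose that the ruling through some non-flat point is not radial. Then it is a complete line. It lies in a developed half-plane $\{x_2>0\}$ that has the apex on its boundary and covers $C_\Theta$ with bounded multiplicity. By (F2), $D^2Y$ is independent of $x_1$ there, and it does not vanish identically. Hence $\int_{\{1<r<R\}}|D^2Y|^2$ grows at least linearly in $R$, contradicting \eqref{eq:growth}. Now (F3) applies.
\end{proof}

Suitable scales for this lemma will be found as follows. For a point $x_h$ let
\begin{equation}\label{eq:q}
q_h(t)=r\int_{\partial B_r(x_h)}|D^2y_h|^2\d\mathcal H^1\,,\qquad r=\exp(-t)\,,
\end{equation}
so that integrals of $q_h$ are bending energies of annuli. Given a function $q\ge0$ on an interval $J$, we call $t\in J$ \emph{$K$-regular} if its distance from the ends of $J$ is at least $|J|^{1/2}$, and $\int_{t-j}^{t+j}q\le Kj$ for all $0<j\le|J|^{1/2}$. By the weak type estimate for the maximal function,
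\begin{equation}\label{eq:weak}
\big|\{t\in J:\ t\text{ is not $K$-regular}\}\big|\le\frac CK\int_Jq+2|J|^{1/2}\,.
\end{equation}
Suppose that $|J_h|\to\infty$, that $t_h\in J_h$ is $K$-regular for $q_h$, and that $r_h=\exp(-t_h)\ge h^{1-\delta}$ for some $\delta>0$. The membrane energy of the maps \eqref{eq:blow} is then at most $\Lambda h^{2\delta}L$, so Lemma \ref{lem:cone} applies to them.

\subsection{Concentration of curvature}
Fix $b,c$ and a closed Euclidean disc $\overline B$. Choose $\e$ by Lemma \ref{lem:scale}, with $A_h$ a fixed, slightly larger disc. Let $\mu_h$ be the image of the signed measure $\det D^2f_h\d x$ on $\overline B$ under $x\mapsto(x,\nabla f_h(x))$. By \eqref{eq:p1} and \eqref{eq:mass}, these measures have bounded supports and bounded masses. After passing to a subsequence, they converge weakly-$*$ to a signed measure $\mu$ on $\overline B\times\R^2$.

\begin{lemma}\label{lem:atomic}
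There is a countable set $V_B$ such that $|\mu|\big((B\setminus V_B)\times\R^2\big)=0$, and such that for each $x\in V_B$, suitable blow-ups \eqref{eq:blow} converge along a subsequence to a d-cone.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\R^2)$. The constants below may depend on $\psi$, $b$, $c$, $B$ and the sequence. We write
\[
\mathcal F_h(\chi)=\int_B\chi\,\psi(\nabla f_h)\det D^2f_h\d x\,,\qquad\chi\in C^1_c(B)\,,\quad|\chi|\le1\,.
\]

\emph{Step 1: The cubic estimate.} Let $W=\psi(\nabla f_h)(m_h\cdot n)^2$. By \eqref{eq:p1}, $|W|\le C$ and $|DW|\le C(1+\theta_\e/\e)$. We use \eqref{eq:p3}, insert \eqref{eq:K}, and integrate by parts once:
\[
|\mathcal F_h(\chi)|\le C\int|D(\chi W)|\,|DG|+C\int|\chi|\,\e^{-2}(\theta_\e^3+\omega_\e)\,.
\]
By \eqref{eq:good} and H\"older's inequality, $\int_B\e^{-1}\theta_\e^2\le C\e^{3/5}$. With \eqref{eq:p1} we obtain
\[
|\mathcal F_h(\chi)|\le C\int|\chi|\,\e^{-2}\theta_\e^3+C\e^{3/5}\|D\chi\|_{L^\infty}+o(1)\,.
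\]
Consequently, by \eqref{eq:double} and \eqref{eq:good},
\begin{equation}\label{eq:cubic}
|\mathcal F_h(\chi)|\le C\delta^{1/2}+C\e^{3/5}\|D\chi\|_{L^\infty}+o(1)\qquad\text{if }\theta_\e\le\delta\text{ on }\{\chi\ne0\}\,.
\end{equation}

\emph{Step 2: Cones at the exceptional points.} Fix $\delta>0$. Let $x_1^h,\dots,x_N^h$ be a maximal $2\e$-separated subset of $\{x\in\overline B:\theta_\e(x)>\delta\}$. By \eqref{eq:double} and \eqref{eq:good}, $N\le C\delta^{-5/2}$. Along a subsequence, $N$ is constant and $x_j^h\to x_j$.

Let $q$ be the sum of the functions \eqref{eq:q} for these points. Its mean over $J_h=[L/40,L/20]$ is at most $40N\Lambda$. By \eqref{eq:weak}, for large $K$ there is a $K$-regular $t_h\in J_h$ whose distance from all the numbers $-\log|x_i^h-x_j^h|$ exceeds $L^{1/2}$. Put $r_h=\exp(-t_h)$. Since $r_h\ge h^{1/20}$, we have $\e^{3/5}/r_h\to0$.

The points now form clusters of diameter $o(r_h)$ whose mutual distances are $\gg r_h$. Keep one point from each cluster. The discs $B_{2r_h}(x_j^h)$ are then disjoint, and $\theta_\e\le\delta$ on $\overline B\setminus\bigcup_jB_{r_h}(x_j^h)$. By Lemma \ref{lem:cone}, we may assume that the blow-ups at each $x_j^h$ at the scale $r_h$ converge to a cone. This cone is either linear or a d-cone. Let $V^\delta$ be the set of the limits $x_j$ of those points for which it is a d-cone.

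\emph{Step 3: Linear cones carry no curvature.} Let $\chi\in C_c^1(B\setminus V^\delta)$ with $|\chi|\le1$. Fix $\chi_0\in C_c^1(B_2;[0,1])$ with $\chi_0=1$ on $B_1$, and set $\chi_j=\chi_0((x-x_j^h)/r_h)$. By \eqref{eq:cubic},
\[
\limsup_{h\to0}\Big|\mathcal F_h\Big(\chi-\sum_j\chi\chi_j\Big)\Big|\le C\delta^{1/2}\,.
\]
If the $j$-th cone is a d-cone, then $\chi\chi_j=0$ for small $h$. If it is linear, choose a bounded smooth $\Psi$ with $\partial_1\Psi=\psi$. Integration by parts gives
\[
\mathcal F_h(\chi\chi_j)=-\int\Psi(\nabla f_h)\det\big(\chi_j\nabla\chi+\chi\nabla\chi_j,\ \nabla\partial_2f_h\big)\d x\,.
\]
The term with $\nabla\chi$ is $O(r_h\sqrt L)$. In the other term we substitute $x=x_j^h+r_hv$. It becomes an integral over $1<|v|<2$, with no remaining factor of $r_h$. On this annulus the maps $v\mapsto\nabla f_h(x_j^h+r_hv)$ converge weakly in $W^{1,2}$, and hence strongly in $L^2$, to a constant. Therefore $\mathcal F_h(\chi\chi_j)\to0$.

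We conclude that $|\int\chi(x)\psi(a)\d\mu|\le C\delta^{1/2}$, with $C$ independent of $\chi$ and $\delta$. So the projection of $\psi\mu$ to $\overline B$ has total variation at most $C\delta^{1/2}$ on $B\setminus V^\delta$. The sets $V^\delta$ do not depend on $\psi$, and the lemma follows with $V_B=\bigcup_{l\in\mathbb N}V^{1/l}$.
\end{proof}

The measure $\mu$ counts critical points with signs, so maxima might cancel against saddles. We avoid this by a test function that depends only on the level sets of $f_a$ with their holes filled in.

\begin{lemma}\label{lem:max}
For almost every $a\in\R^2$, the function $f_a$ has a unique maximum point in $\overline B$. For almost every $a\in P(B)$, this point lies in $V_B$.
\end{lemma}

\begin{proof}
If $x$ is a maximum point of $f_a$, then $-x$ is a subgradient of the convex function $a\mapsto\max_{\overline B}f_a$. This proves the first claim.

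For a Lipschitz function $g$ on $\overline B$ set
\[
\hat g(x)=\inf\Big\{\max_\alpha g:\ \alpha\text{ is a path in }\overline B\text{ from }x\text{ to }\partial B\Big\}\,.
\]
Then $\hat g$ is Lipschitz, $g\le\hat g\le\max g$, and $\hat g=g$ on $\partial B$. Moreover $\|\hat g_1-\hat g_2\|_{L^\infty}\le\|g_1-g_2\|_{L^\infty}$.

Suppose that $g$ is smooth with nondegenerate critical points, and that $t$ is a regular value with $\max_{\partial B}g<t<\max g$. Then $\{\hat g\ge t\}$ is the union of the closed Jordan domains bounded by the outermost components of $\{g=t\}$, and there is at least one of these. On their boundaries $\nabla g$ is normal and nonzero. By the Poincar\'e--Hopf theorem, the indices of the critical points in each domain add up to $1$. Averaging over $t\in(\max g-\tau,\max g)$, we get
\begin{equation}\label{eq:count}
\sum_{\nabla g(x)=0}\sgn\det D^2g(x)\,\Big(1-\frac{\max g-\hat g(x)}{\tau}\Big)_+\ge1
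\qquad\text{if }0<\tau<\max g-\max_{\partial B}g\,.
\end{equation}

Let $0\le\psi\in C_c(P(B))$, and let $\tau$ be smaller than the minimum of $\max f_a-\max_{\partial B}f_a$ over the support of $\psi$. Set
\[
\Phi(x,a)=\psi(a)\Big(1-\frac{\max f_a-\hat f_a(x)}{\tau}\Big)_+\,,
\]
and define $\Phi_h$ in the same way with $f_h-a\cdot x$ in place of $f_a$. By Sard's theorem, the area formula and \eqref{eq:count}, we have $\int\Phi_h\d\mu_h\ge\int\psi\d a$ for small $h$. Since $\Phi$ is continuous and $\Phi_h\to\Phi$ uniformly, $\int\Phi\d\mu\ge\int\psi\d a$. Letting $\tau\to0$, we find
\[
\int\psi\d a\le\int_S\psi(a)\d|\mu|\,,\qquad S=\big\{(x,a)\in B\times P(B):\ \hat f_a(x)=\max f_a\big\}\,.
\]
Thus $|E|\le|\mu|(S\cap(B\times E))$ for all Borel sets $E\subset P(B)$.

If $f_a$ has a unique maximum point, then every other point can be joined to $\partial B$ by a path that avoids it. So the maximum point is the only $x$ with $(x,a)\in S$. Take for $E$ the set of $a\in P(B)$ for which the maximum point is unique and does not lie in $V_B$. Lemma \ref{lem:atomic} gives $|E|=0$.
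\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By changing the signs of $a,b,c$, it suffices to consider maxima. Apply Lemma \ref{lem:max} to all closed discs in the chart with rational center and radius, and discard the countably many exceptional null sets of $a$. If $f_a$ has a local maximum at $x$, then $x$ is the unique maximum point in every sufficiently small rational disc $B\ni x$. Hence $a\in P(B)$ and $x\in V_B$. Letting $B$ shrink to $x$ in \eqref{eq:P}, we obtain the second assertion of (i). In particular, the countably many points of $\bigcup_BV_B$ that are not atoms of $\lambda$ account for a null set of $a$. All other points of $\bigcup_BV_B$ in the chart are vertices.

(ii) If $\overline B\subset M\setminus\overline V$, then the open set $P(B)$ is null by (i), and hence empty. Now apply Lemma \ref{lem:ruled}.

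(iii) Normalize $x=0$ and $y(x)=0$, and let $Y_r(v)=y(rv)/r$. Up to the factor $1/r$, the function \eqref{eq:fa} for $Y_r$ with parameters $(a,b,c)$ is the function \eqref{eq:fa} for $y$ with parameters $(a,b,c/r)$. Given a disc $B\subset\R^2$, the vector $b+2cy/r$ is bounded on $rB$, uniformly in $r$. By (i), the set $P(B)$ for $Y_r$ has measure at most $C\lambda(V\cap rB)$. This tends to zero if $0\notin\overline B$ or if $x\notin V$. By Fatou's lemma, the set $P(B)$ for $Y$ is then null, and hence empty.

So $Y$ is ruled in $\R^2\setminus\{0\}$, and it is ruled in $\R^2$ if $x\notin V$. If some ruling is a complete line, then $Y$ is a cylinder by (F2). Otherwise $Y$ is linear if $x\notin V$, and a cone by (F3) if $x\in V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Let $x(t)$ parametrize $\Gamma$ by arclength, with unit normal $N$ and $x''=kN$. Suppose that $k(0)\ne0$. Let $N^\pm$ be the two one-sided values of $\partial_Ny$, where $+$ is the side into which $N$ points. They are distinct unit vectors orthogonal to $(y\circ x)'$, and $(y\circ x)''\cdot N^\pm=k$.

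Choose $c=0$ and $b=N^-(0)-N^+(0)$. At $t=0$ we have
\[
b\cdot(y\circ x)'=b\cdot(y\circ x)''=0\,,\qquad b\cdot N^-=-b\cdot N^+=:\delta>0\,.
\]
Let $a_0=\frac\delta2\sgn k(0)\,N(0)$. Near $x(0)$, the function $f_{a_0}$ decreases at a positive rate as one leaves $\Gamma$ normally to either side, and $f_{a_0}\circ x$ has a nondegenerate maximum at $t=0$. Hence, for $a$ close to $a_0$, the function $f_a$ has a local maximum at a point $x(t(a))$. By the implicit function theorem, $t(a)$ is $C^1$ with nonzero gradient. Thus $x(t(a))\in V$ only for a null set of $a$, contradicting Theorem \ref{thm:main}(i).

(b) A ruling has length at most $\operatorname{diam}y(M)$, so both of its ends lie in $V$. On a compact flat surface with cone points, there are only finitely many geodesic segments of bounded length between the points of a finite set.

(c) The upper bound is \eqref{eq:upper}. A low energy sequence with the given boundary values converges uniformly on the closed disc. Suppose that it has no vertex. By Theorem \ref{thm:main}(i), Lemma \ref{lem:ruled}(a) applies to the unit disc. So the origin is in the convex hull of boundary points whose distances are preserved by $y$. Consecutive points are separated by an angle of at most $\pi$, and this angle equals the spherical distance of their images. Hence $\gamma$ is a geodesic between them. Since $\gamma$ is $C^1$, it is a great circle, a contradiction. In particular $\lambda\ne0$ for every low energy sequence, which gives the lower bound.
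\end{proof}

\section{Proof of Theorems \ref{thm:one} and \ref{thm:several}}

\subsection{The energy of a disclination}
Let $\Theta\notin2\pi\mathbb N$. Optimal curves exist by the direct method. They are not geodesics, so the length constraint is nondegenerate, and they are closed elasticae. That is, they are smooth and satisfy $2\kappa''+\kappa^3+c_0\kappa=0$ for a constant $c_0$; see \cite{LS}. All we need from this is that $\gamma$ is smooth and that $\kappa$ has finitely many zeros. In particular, no arc of $\gamma$ lies on a great circle.

Let $y_h$ be a low energy sequence on a sheet that contains the ball $B_R$ about the apex $0$ of $C_\Theta$. We normalize $y_h(0)=0$, and define $q_h$ by \eqref{eq:q} with $x_h=0$.

\begin{lemma}\label{lem:neck}
Let $\delta>0$, and let $J_h\subset(\log\frac1R,(1-\delta)L]$ be intervals with $|J_h|\to\infty$. Then
\[
\liminf_{h\to0}\fint_{J_h}q_h\ge\E(\Theta)\,.
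\]
If these averages converge to $\E(\Theta)$, then along a subsequence there are $t_h\in J_h$ with $\operatorname{dist}(t_h,\partial J_h)\to\infty$ such that, for $r_h=\exp(-t_h)$, the maps $y_h(r_h\,\cdot)/r_h$ converge locally uniformly to an optimal cone.
\end{lemma}

\begin{proof}
We may assume that the averages converge to some $\alpha<\infty$. By \eqref{eq:weak}, for large $K$ there are $K$-regular points $t_h$ with
\[
\limsup_{h\to0}\int_{t_h}^{t_h+1}q_h\le\alpha_K:=\frac{\alpha}{1-C\alpha/K}\,.
\]
By Lemma \ref{lem:cone}, a subsequence of the corresponding blow-ups converges to a cone $y_{\gamma_K}$. Lower semicontinuity gives $\int\kappa^2\le\alpha_K$ for $\gamma_K$. Letting $K\to\infty$ we obtain $\alpha\ge\E(\Theta)$. In the case of equality, a subsequence of $\gamma_K$ converges weakly in $W^{2,2}$ to an optimal curve, and a diagonal argument completes the proof.
\end{proof}

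Applying the lemma to $J_h=[\log\frac1{R'},(1-\delta)L]$ and letting $R',\delta\to0$, we get
\begin{equation}\label{eq:atom}
\lambda(\{0\})\ge\E(\Theta)\,.
\end{equation}

\subsection{Propagation of the conical shape}

\begin{proposition}\label{prop}
If $\lambda(B_R)=\E(\Theta)$, then $y$ is an optimal cone on $B_R$.
\end{proposition}

\begin{proof}
Fix $R_2<R_1<R$. It suffices to prove the claim on $B_{R_2}$.

\emph{Step 1: A small scale at which the sheet is conical.} Let $t_1=\log(1/R_1)$. We apply Lemma \ref{lem:neck} to $[\delta L,(1-\delta')L]$, subtract the result from the bending energy in $B_{R_1}$, and let $\delta'\to0$. This gives
\[
\limsup_{h\to0}\frac1{\delta L}\int_{t_1}^{\delta L}q_h\le\E(\Theta)\qquad\text{for every }\delta\in(0,1)\,.
\]
The same then holds with $\delta$ replaced by some $\delta_h\to0$ with $\delta_hL\to\infty$. Applying the lemma to $[t_1,\delta_hL]$, we find radii $r_h\to0$ with $r_h\ge h^{\delta_h}$, and an optimal curve $\gamma$, such that
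\begin{equation}\label{eq:start}
y_h(r_h\,\cdot)/r_h\to y_\gamma\quad\text{locally uniformly},\qquad\lambda_h(B_{R_1}\setminus B_{r_h/2})\to0\,.
\end{equation}
Use Lemma \ref{lem:scale} for $A_h=\{r_h\le r\le R_2\}$. By \eqref{eq:mass} and \eqref{eq:start}, the mollifications satisfy
\begin{equation}\label{eq:small}
\sup_{A_h}|u_h-y_h|=o(r_h)\,,\qquad\int_{A_h}|\det D^2(b\cdot u_h)|\d x\to0\quad\text{for all }b\in\R^3\,.
\end{equation}

\emph{Step 2: A continuity argument.} Choose $\ell\le\min(1,\Theta/2)$ such that $\gamma$ is injective on closed arcs of length $\ell$. By compactness, there is $\eta>0$ such that
\begin{equation}\label{eq:eta}
\text{for each }e\in S^2,\text{ every arc of length }\ell/3\text{ contains a point with }|e\cdot\gamma|>5\eta\,.
\end{equation}
Let $\rho_h\le R_2$ be the largest radius such that
\begin{equation}\label{eq:boot}
|y_h(r,\phi)-r\gamma(\phi)|\le\eta r\qquad\text{for }r_h\le r\le\rho_h\text{ and all }\phi\,.
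\end{equation}
By \eqref{eq:start}, $\rho_h/r_h\to\infty$. Along a subsequence, $y_h(\rho_h\,\cdot)/\rho_h$ converges uniformly on the closed unit ball to a map $Y$ with $|Y-y_\gamma|\le\eta r$. We shall prove that $Y=y_\gamma$. Then \eqref{eq:boot} is strict at $r=\rho_h$ for small $h$. Hence $\rho_h=R_2$, and the proposition follows.

\emph{Step 3: $Y$ is a cone on $B_{1/2}$.} The rescaled maps form a low energy sequence for the thickness $h/\rho_h$. By \eqref{eq:start}, their limit measure vanishes away from the apex. So $Y$ is ruled in the punctured unit ball, by Theorem \ref{thm:main}(ii).

A non-radial ruling that meets $B_{1/2}$ subtends an angle of at least $\pi/2$. Its image is straight, and thus orthogonal to some $e\in S^2$. Then $|e\cdot\gamma|\le\eta$ over that angle, contrary to \eqref{eq:eta}. So all rulings that meet $B_{1/2}$ are radii, and (F3) gives
\[
Y=r\sigma(\phi)\text{ on }\overline{B_{1/2}}\,,\qquad|\sigma|=1\,,\quad|\sigma'|\le1\,,\quad|\sigma-\gamma|\le\eta\,.
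\]
It is enough to show that $\sigma=\gamma$. Indeed, the radii with $\kappa(\phi)\ne0$ are then rulings. They are therefore taut up to $r=1$, and they are dense.

\emph{Step 4: Sign changes persist.} Let $J$ be a closed arc of length at most $\ell$. We identify the sector over $J$ with a planar sector, and write $x=re_\phi$ with $e_\phi=(\cos\phi,\sin\phi)$. For $a\in\R^2$ and $|b|\le2$ put
\[
F_\gamma(\phi)=b\cdot\gamma(\phi)-a\cdot e_\phi\,,\qquad F_\sigma(\phi)=b\cdot\sigma(\phi)-a\cdot e_\phi\,.
\]
We claim the following. \emph{Suppose that $|F_\gamma|\ge4\eta$ at both ends of $J$, and that $F_\gamma$ takes nonzero values of alternating signs at points $s_1<\dots<s_k$ of $J$. Then there are points $\phi_1<\dots<\phi_k$ of $J$ such that $F_\sigma(\phi_i)$ has the sign of $F_\gamma(s_i)$, and}
\begin{equation}\label{eq:depth}
|F_\sigma(\phi_i)|\ge\tfrac16\min(|F_\gamma(s_i)|,\eta)\,.
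\end{equation}

To prove this, let $U_h=\{r_h\le r\le\rho_h/2,\ \phi\in J\}$ and $F_h=b\cdot u_h-a\cdot x$. By \eqref{eq:small} and \eqref{eq:boot}, $F_h$ has a constant sign on each of the two radial sides of $U_h$, and $|F_h|\ge\eta r$ there for small $h$. By \eqref{eq:start}, $F_h=rF_\gamma(\phi)+o(r_h)$ for $r_h\le r\le2r_h$.

Fix $i$, say with $F_\gamma(s_i)>0$, and let $t=\frac12\min(F_\gamma(s_i),\eta)$. Since $|J|\le1$, the vectors $a'$ with $tr/3\le a'\cdot x\le tr$ on the sector form a set of positive measure. By \eqref{eq:small}, the measure of $\nabla F_h(U_h)$ tends to zero. So we may choose such an $a'$ for which $g=F_h-a'\cdot x$ has no critical point in $U_h$. We have $g(r_h,s_i)\ge(t-o(1))r_h$. Let $D$ be the component of $\{g>0\}$ in $U_h$ that contains this point.

Suppose that $D$ does not meet the outer arc. Then it does not meet the radial sides either, because $g$ has a constant sign on each of them. The maximum of $g$ over $D$ is attained, and it cannot be attained at an interior point of $U_h$. So it is attained at a point $(r_h,s)$. But
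\[
g(r,s)=\frac r{r_h}\,g(r_h,s)+o(r_h)\qquad\text{for }r_h\le r\le2r_h\,.
\]
This radial segment therefore lies in $D$, and $g(2r_h,s)>g(r_h,s)$, a contradiction.

Hence there is a path in $U_h$ from $(r_h,s_i)$ to a point $(\rho_h/2,\phi_i^h)$ along which $F_h>tr/3$. The case $F_\gamma(s_i)<0$ is symmetric. Consecutive paths are disjoint, since $F_h$ has opposite signs on them. As $U_h$ is a topological rectangle, it follows that $\phi_1^h<\dots<\phi_k^h$. Letting $h\to0$ along a subsequence proves the claim; the order remains strict because the signs alternate.

\emph{Step 5: There are no additional sign changes.} Let $N_\gamma(e,J)$ and $N_\sigma(e,J)$ be the numbers of sign changes of $e\cdot\gamma$ and $e\cdot\sigma$ on $J$. They are lower semicontinuous in $e$, and invariant under positive scaling of $e$. Call $J$ \emph{admissible} for $e\in S^2$ if $|J|\le\ell$ and $|e\cdot\gamma|>5\eta$ at both ends. For such arcs, Step 4 gives $N_\sigma(e,J)\ge N_\gamma(e,J)$. By \eqref{eq:eta}, every admissible arc is part of a partition of $\R/\Theta\mathbb Z$ into admissible arcs. At the endpoints of these arcs, $e\cdot\sigma\ne0$. For almost every $e$ all zeros of $e\cdot\gamma$ are simple, and Crofton's formula gives
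\[
\int_{S^2}\#\{e\cdot\sigma=0\}\d e=4\int_0^\Theta|\sigma'|\d\phi\le4\Theta=\int_{S^2}\#\{e\cdot\gamma=0\}\d e\,.
\]
We conclude that
\begin{equation}\label{eq:crofton}
N_\sigma(e,J)=N_\gamma(e,J)\qquad\text{for almost every }e\text{ and all }J\text{ admissible for }e\,.
\end{equation}

\emph{Step 6: $\sigma=\gamma$.} Let $s$ be such that $\kappa(s)\ne0$, and such that the great circle tangent to $\gamma$ at $s$ is not tangent at any other $s'$ with $|s-s'|\le\ell$.

This excludes only countably many $s$. To see this, let $\nu_0=\gamma\times\gamma'$, so that $\nu_0'=-\kappa\gamma'$. A second tangency means that $\nu_0(s')=\pm\nu_0(s)$. Each of the finitely many $s'$ with $\kappa(s')=0$ gives an isolated set of such $s$. If $\kappa(s')\ne0$, then $\gamma(s')\ne\pm\gamma(s)$ by the choice of $\ell$, and so $\gamma'(s')\ne\pm\gamma'(s)$. The curves $\nu_0$ and $\pm\nu_0$ then cross transversally, and the pair $(s,s')$ is isolated. By continuity, it suffices to prove $\sigma(s)=\gamma(s)$ for the remaining $s$.

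Let $\nu=\pm\nu_0(s)$, with the sign chosen so that $\nu\cdot\gamma$ has a local maximum at $s$. Choose an arc $J\ni s$ that is admissible for $\nu$. Apart from $s$, the function $\nu\cdot\gamma$ has only simple zeros in $J$, say $k$ of them. If $v\cdot\gamma(s)<0$ and $\tau>0$ is small, then $N_\gamma(e,J)=k$ for all $e$ near $\nu+\tau v$. By \eqref{eq:crofton} and lower semicontinuity,
\begin{equation}\label{eq:k}
N_\sigma(\nu+\tau v,J)\le k\qquad\text{if }v\cdot\gamma(s)<0\text{ and }\tau>0\text{ is small}\,.
\end{equation}
In particular $N_\sigma(\nu,J)\le k$.

Pick one point in each of the $k+2$ intervals into which the zeros of $\nu\cdot\gamma$ divide $J$, and add the point $s$. This gives $s_1<\dots<s_{k+3}$, with $s=s_j$ for some $j$. Fix $\delta\in(0,1)$, and for small $t>0$ apply Step 4 to
\[
F_\gamma(\phi)=\nu\cdot\gamma(\phi)+t\big[\cos(\phi-s)-(1-\delta)\,\gamma(s)\cdot\gamma(\phi)\big]\,.
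\]
Since $F_\gamma(s)=t\delta>0$, the signs at the points $s_i$ alternate. We obtain $\phi_1^t<\dots<\phi_{k+3}^t$, and we may assume that $\phi_i^t\to\phi_i$ as $t\to0$.

For $i\ne j$, the lower bound \eqref{eq:depth} stays away from zero as $t\to0$. So $\nu\cdot\sigma$ has the sign of $\nu\cdot\gamma(s_i)$ at $\phi_i$, and also at $\phi_i^t$ for small $t$. Since $N_\sigma(\nu,J)\le k$, it follows that $\nu\cdot\sigma(\phi_j^t)\le0$. On the other hand, $F_\sigma(\phi_j^t)>0$. In the limit we get
\[
\nu\cdot\sigma(\phi_j)=0\,,\qquad\cos(\phi_j-s)\ge(1-\delta)\,\gamma(s)\cdot\sigma(\phi_j)\,.
\]
Suppose that $v:=\sigma(\phi_j)-\gamma(s)\ne0$. Then $v\cdot\gamma(s)<0<v\cdot\sigma(\phi_j)$. For small $\tau>0$, the function $(\nu+\tau v)\cdot\sigma$ thus has alternating signs at $\phi_1,\dots,\phi_{k+3}$, contradicting \eqref{eq:k}. Hence $\sigma(\phi_j)=\gamma(s)$ and $\cos(\phi_j-s)\ge1-\delta$. Letting $\delta\to0$ gives $\sigma(s)=\gamma(s)$.
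\end{proof}

\subsection{Proof of Theorems \ref{thm:one} and \ref{thm:several}}

\begin{proof}[Proof of Theorem \ref{thm:one}]
The energy asymptotics follow from \eqref{eq:upper} and \eqref{eq:atom}. For a sequence as in the theorem we have $\lambda(M)=\E(\Theta)$, so the limit is an optimal cone by Proposition \ref{prop}. The convergence is uniform because of the bound in $W^{1,4}(M)$. It is strong in $W^{1,2}$ because $\int|Dy_h|^2\to2|M|=\int|Dy|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:several}]
If the claim fails, there is a low energy sequence with $\lambda(M)\le\sum_{x\in\Sigma}\E(\Theta(x))$. By \eqref{eq:atom}, $\lambda=\sum_{x\in\Sigma}\E(\Theta(x))\delta_x$, and hence $V=\Sigma$. By Proposition \ref{prop}, $y$ is a translate of an optimal cone near each disclination. In such a cone all taut segments are radial, since otherwise an arc of $\gamma$ would lie on a great circle.

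Take a geodesic segment from $x_0\in\Sigma$ to $x_1\in\Sigma$ with no disclination in its interior. Consider a geodesic that leaves $x_0$ in a slightly different direction, chosen so that $\kappa\ne0$ there. It reaches the conical neighborhood of $x_1$ without meeting $\Sigma$, and it is not radial in that neighborhood. Its points near $x_0$ are non-flat, and their ruling must be this geodesic. By Theorem \ref{thm:main}(ii) it is therefore still taut near $x_1$, a contradiction.
\end{proof}

\begin{remark}\label{rem}
Suppose that a straight segment cuts $M$ into two parts, each isometric to a bounded subset of a cone that contains the apex. Suppose also that the segment is seen from each apex under an angle smaller than half the cone angle. On each part we can then use a cone $y_\gamma$ whose curve is a geodesic on a neighborhood of that angle. Both maps are affine isometries near the segment, so they fit together after a Euclidean motion. By \eqref{eq:upper}, $\inf I_h\le Ch^2\log\frac1h$. For such sheets Theorem \ref{thm:main} applies to all almost minimizers, and under the hypotheses of Theorem \ref{thm:several} the interaction energy is exactly of order $h^2\log\frac1h$.
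\end{remark}

\end{document}
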